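\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remarks}[Theorem]{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Index}{Index}
\DeclareMathOperator{\Sig}{Sig}
\DeclareMathOperator{\diag}{diag}
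\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ran}{Ran}

\title{Index Theory of Banded Unitaries\\ and Shift--Coin Factorisation in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every banded unitary on a one-dimensional lattice is a finite product of conditional shifts and coins. We determine what becomes of this statement for translation-invariant unitaries on $\Z^d$. The index of a pair of projections and the Cayley transform, taken over a Laurent polynomial ring instead of its $C^*$-completion, lead to a complete set of obstructions. These form a finite $2$-group, which vanishes exactly for $d\le 5$. With position-dependent coins, a factorisation always exists if and only if $d\le4$ or $d$ is odd. Similarly, all translation-invariant banded projections have compactly supported orthonormal Wannier bases if and only if $d\le 3$ or $d$ is even. In two variables, we also show that every isometry with trigonometric polynomial entries extends to a unitary of the same kind.
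\end{abstract}

\section{Introduction}

A quantum walk on $\ell^2(\Z^d,\C^n)$ can be specified in two ways. One may ask for a unitary that is \emph{banded}, so that a particle moves a bounded distance in each time step. Or one may write down a protocol, a finite product of conditional shifts and of coins that act within single cells. Every protocol is banded, and a basic problem of the subject is whether the converse holds.

For $d=1$ it does. The translation-invariant case is the classical factorisation of paraunitary matrices~\cite{Vaid}. The flow of Kitaev~\cite{Kitaev} was shown by Gross, Nesme, Vogts and Werner to classify all banded unitaries on a chain up to local gates~\cite{GNVW}, and Cedzich, Geib and Werner gave an algorithm that factorises them into shifts and coins~\cite{CGW}. These arguments are specific to a chain. In two variables, the usual factorisation into factors of degree one can already fail~\cite{Park,VL}, but this does not exclude longer protocols that use auxiliary components or position-dependent coins. To our knowledge, the problem in higher dimensions has remained open.

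This paper solves it for translation-invariant walks in every dimension. All such walks are protocols when $d\le5$. In dimension six there is a $\Z/2$-valued obstruction, and it cannot be removed by auxiliary components, position-dependent gates or permutations of the lattice.

The question is tied to one about projections. Sathe, Harper and Roy showed that the range of a banded projection on a chain has an orthonormal basis of compactly supported Wannier functions, and obtained partial results in higher dimensions~\cite{SHR}. Weaker kinds of bases are well understood. Compactly supported bases that need not be orthogonal are governed by algebraic $K$-theory~\cite{Read}. Exponential localisation and norm-closed notions of locality are governed by topological invariants, see~\cite{Bols,CS} for recent results. Neither theory gives an obstruction for a translation-invariant banded projection. We show that requiring orthogonality and compact support together does give one, first in dimension five.

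Our approach comes from Bourne's work on \emph{chiral unitaries}, that is, products of two self-adjoint unitaries~\cite{Bourne}. There the index of a pair of projections~\cite{ASS} and the Cayley transform are set up over a coefficient $C^*$-algebra, so that a half-space problem has an index in the $K$-theory of the boundary. We use the same tools over the ring of Laurent polynomials, where the index retains information that is lost in the completion. The price is that there is no functional calculus. In its place we use chiral unitaries whose two reflections are built from matrices with scalar Gram matrix, and which are therefore polynomial.

There is a parallel with quantum cellular automata, which are trivial in two dimensions~\cite{FH} and have non-trivial examples in three~\cite{HFH}. In particular, Haah has classified Clifford automata through the $L$-theory of Laurent polynomial rings over finite fields~\cite{Haah}. We also use $L$-theory. In our setting, however, the forms are positive definite and their Witt classes only record the rank. The obstruction is instead a cokernel, which compares indefinite forms with topological $K$-theory.

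\subsection{Outline and main results}

Section~\ref{sec:banded} introduces the group $\calW_d$ of translation-invariant banded unitaries modulo shifts and constant coins, and the group $\calP_d$ of translation-invariant banded projections modulo trivial ones. Auxiliary components are allowed in both. Section~\ref{sec:resume} collects the results that we take from the literature.

In Section~\ref{sec:cayley} we construct a polynomial Cayley transform and use it to prove that the index of a pair of projections gives a splitting $\calW_d\cong\calW_{d-1}\oplus\calP_{d-1}$. Section~\ref{sec:class} combines this with a Toeplitz index formula to obtain our main result, Theorem~\ref{thm:main}:
\[
 \calP_d\cong\bigoplus_{k\ge2}\bigl(\Z/2^{k-1}\bigr)^{\binom{d}{2k+1}},\qquad
 \calW_d\cong\bigoplus_{k\ge2}\bigl(\Z/2^{k-1}\bigr)^{\binom{d}{2k+2}}.
\]

In Section~\ref{sec:strong} we drop the requirement that the protocol or basis be translation invariant. Exactly the summand that involves all $d$ directions survives, and we call it the strong index (see Table~\ref{table}). It is the only obstruction to a compactly supported orthonormal basis (Theorem~\ref{thm:wannier}) and to a shift--coin factorisation (Theorem~\ref{thm:walks}), with no auxiliary components needed. Finally, we show that in the plane the basis can be chosen invariant under the full lattice. This solves the two-variable case of the unitary matrix extension problem from wavelet theory.

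\begin{table}[ht]
\centering\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lccccc}
\hline
$d$ & $\le4$ & $5$ & $6$ & $7$ & $8$\\
\hline
$\calP_d$ & $0$ & $\Z/2$ & $(\Z/2)^6$ & $(\Z/2)^{21}\oplus\Z/4$ & $(\Z/2)^{56}\oplus(\Z/4)^8$\\
$\calW_d$ & $0$ & $0$ & $\Z/2$ & $(\Z/2)^7$ & $(\Z/2)^{28}\oplus\Z/4$\\
strong index, projections & $0$ & $\Z/2$ & $0$ & $\Z/4$ & $0$\\
strong index, walks & $0$ & $0$ & $\Z/2$ & $0$ & $\Z/4$\\
\hline
\end{tabular}
\caption{The obstruction groups in low dimensions.}\label{table}
\end{table}

\section{Banded unitaries and projections}\label{sec:banded}

\subsection{Basic definitions}

A \emph{cell space} over $\Z^d$ is a Hilbert space $\calH=\bigoplus_{x\in\Z^d}\C^{m(x)}$ with $m\ge0$ bounded, together with its standard basis. A bounded operator between cell spaces is \emph{banded}, of bandwidth at most $r$, if its $(x,y)$ block vanishes for $|x-y|_\infty>r$. For $D\subset\{1,\dots,d\}$, a cell space or operator is \emph{$D$-invariant} if it is invariant under translations in the directions in $D$. It is \emph{periodic} if it is invariant under $L\Z^d$ for some $L\geq 1$.

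Let $R_d=\C[z_1^{\pm1},\dots,z_d^{\pm1}]$, with the conjugate-linear involution $z_j^*=z_j^{-1}$. We identify $z_j$ with the unit translation in direction $j$. Then $M_n(R_d)$ is the algebra of translation-invariant banded operators on $\ell^2(\Z^d,\C^n)$. We write $\ev_j$ for the substitution $z_j=1$.

Matrices over $R_d$ are also functions on the torus $\T^d$, and norms and inequalities refer to this picture. Thus $c>0$ means that $c$ is positive definite at every point. On the other hand, \emph{invertible} and \emph{left invertible} always mean over the ring $R_d$, unless we add the word `pointwise'.

\begin{Definition}
A \emph{coin} is a unitary of bandwidth $0$. The \emph{conditional shifts} are the matrices $S_j=\diag(z_j,1,\dots,1)$. We denote by $U_n(R_d)$ the unitary group of $M_n(R_d)$, and by $E_n(R_d)$ the subgroup generated by $S_1,\dots,S_d$ and the constant coins $U(n)$. Their unions under $U\mapsto U\oplus\one$ are $U(R_d)$ and $E(R_d)$.
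\end{Definition}

Note that $E_n(R_d)$ contains every diagonal matrix whose entries are monomials $z^\alpha$.

\subsection{The group of quantum walks}

Our first use of a chiral unitary is an exact form of the oblivious amplitude amplification of Berry et al.~\cite{BCCKS}.

\begin{Proposition}\label{prop:comm}
The group $E(R_d)$ contains the commutator subgroup of $U(R_d)$.
\end{Proposition}
\begin{proof}
Let $U=\sum_{\alpha\in F}U_\alpha z^\alpha\in U_n(R_d)$ with $F$ finite, so that $\|U_\alpha\|\le1$. Put $\vartheta=r\pi/(2r+1)$, where $r$ is even and so large that $|F|\cos\vartheta\le1$. Choose $\widehat U_\alpha\in U(2n)$ with upper left block $|F|\cos\vartheta\,U_\alpha$, and set
\[
 W=\bigoplus_{\alpha\in F}z^\alpha\widehat U_\alpha\in E(R_d),\qquad
 a\xi=|F|^{-1/2}\bigl((\xi,0)\bigr)_{\alpha\in F}.
\]
Then $a$ is a constant isometry, and the isometry $b=WaU^*$ satisfies $a^*b=\cos\vartheta$. Hence $b=\cos\vartheta\,a+\sin\vartheta\,a'$ for an isometry $a'$ with $a^*a'=0$.

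The self-adjoint unitaries $\Gamma_0=2aa^*-\one$ and $\Gamma_1=2bb^*-\one=W\Gamma_0W^*$ belong to $E(R_d)$. With $a_\phi=\cos\phi\,a+\sin\phi\,a'$, we have $\Gamma_1\Gamma_0a_\phi=a_{\phi+2\vartheta}$. Therefore $(\Gamma_1\Gamma_0)^rb=a_{r\pi}=a$, that is, $(\Gamma_1\Gamma_0)^rWa=aU$. After a constant change of basis, this says that $U\oplus U'\in E(R_d)$ for some unitary $U'$.

Given also $V\in U_n(R_d)$, both $U\oplus U'\oplus\one$ and $V\oplus\one\oplus V'$ lie in $E(R_d)$. Their commutator is $UVU^*V^*\oplus\one\oplus\one$.
\end{proof}

\begin{Definition}
We denote by $\calW_d$ the abelian group $U(R_d)/E(R_d)$.
\end{Definition}

Thus $[U]=0$ if and only if some $U\oplus\one_s$ is a product of shifts and constant coins. We also have $[U\oplus V]=[U]+[V]$.

\subsection{The index of a pair of projections}

Fix $D\subset\{1,\dots,d\}$. For $D$-invariant banded projections, write $P\sim Q$ if $P=v^*v$ and $Q=vv^*$ with $v$ banded and $D$-invariant. In this case
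\begin{equation}\label{eq:swap}
 \begin{pmatrix}\one-P&v^*\\ v&\one-Q\end{pmatrix}
\end{equation}
is a self-adjoint unitary that conjugates $P\oplus0$ to $0\oplus Q$.

\begin{Definition}
We denote by $\calP_d^D$ the set of classes of $D$-invariant banded projections, where $[P]=[Q]$ if $P\oplus\one_{\calH}\sim Q\oplus\one_{\calH'}$ for some $D$-invariant cell spaces $\calH$, $\calH'$. For $D=\{1,\dots,d\}$ we write $\calP_d$.
\end{Definition}

Direct sum makes $\calP_d^D$ an abelian group with $-[P]=[\one-P]$, and shrinking $D$ gives forgetful homomorphisms. In the translation-invariant case, $P\sim\one_m$ means that the translates of $m$ finitely supported vectors form an orthonormal basis of $\Ran(P)$. For $D=\varnothing$, we have $P\sim\one_\calH$ for some $\calH$ if and only if $\Ran(P)$ has an orthonormal basis whose supports have bounded diameter.

Fix a direction $j$. Let $\chi_l$ be the projection onto the cells with $x_j\ge l$, and put $s_l=\chi_{-l}-\chi_l$. We regard the slab $s_l\calH$ as a cell space over $\Z^{d-1}$. Call a $(D\setminus\{j\})$-invariant banded projection $P$ a \emph{half-space projection} if $P-\chi_0=s_l(P-\chi_0)s_l$ for large $l$. Then $P$ is the orthogonal sum of the projections $Ps_l$ and $\chi_l$.

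\begin{Definition}
For half-space projections $P$, $Q$ and a $D$-invariant banded unitary $U$, we define elements of $\calP_{d-1}^{D\setminus\{j\}}$ by
\[
 \Ind(P,Q)=[Ps_l]-[Qs_l]\quad(l\text{ large}),\qquad \Ind_j(U)=\Ind(\chi_0,U\chi_0U^*).
\]
\end{Definition}

\begin{Lemma}\label{lem:add}
We have $\Ind_j(UV)=\Ind_j(U)+\Ind_j(V)=\Ind_j(U\oplus V)$.
\end{Lemma}
\begin{proof}
For $l'$ much larger than $l$, the projection $UPU^*s_{l'}$ is the orthogonal sum of $UPs_lU^*\sim Ps_l$ and $U\chi_lU^*s_{l'}$. The second summand does not depend on $P$, so $\Ind(UPU^*,UQU^*)=\Ind(P,Q)$. Consequently
\[
 \Ind_j(UV)=\Ind(\chi_0,U\chi_0U^*)+\Ind(U\chi_0U^*,UV\chi_0V^*U^*)=\Ind_j(U)+\Ind_j(V).
\]
Additivity under direct sums is clear.
\end{proof}

Shifts and constant coins have index zero, so $\Ind_j$ descends to a homomorphism $\calW_d\to\calP_{d-1}$. In the other direction, for a projection $P$ that does not depend on $z_j$ we put
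\[
 z_j^P=z_jP+\one-P .
\]
By \eqref{eq:swap}, $[P]\mapsto[z_j^P]$ is a well-defined homomorphism $\calP_{d-1}\to\calW_d$. It satisfies
\begin{equation}\label{eq:section}
 \Ind_j\bigl(z_j^P\bigr)=[P],\qquad \ev_j\bigl(z_j^P\bigr)=\one .
\end{equation}

\section{R\'esum\'e on Laurent polynomials and Hermitian forms}\label{sec:resume}

The material in this section is known.

\subsection{Factorisation and Toeplitz operators}

\begin{Theorem}\label{thm:known}\quad
\begin{itemize}\itemsep=0pt
\item[$(i)$] {\rm\cite{Swan}} Finitely generated projective $R_d$-modules are free.
\item[$(ii)$] {\rm\cite{BHS}} If $g\in SL_m(R_d[t])$, then some $g\oplus\one_s$ is a product of elementary matrices $e_{ij}(f)$ with $i\ne j$ and $f\in R_d[t]$.
\item[$(iii)$] {\rm\cite{Dritschel}} If $c\in M_m(R_d)$ and $c>0$, then $c=a^*a$ for a rectangular matrix $a$ over $R_d$.
\item[$(iv)$] {\rm\cite{Rosenblum}} If $c=\sum_{|k|\le N}c_kz^k>0$ is a matrix in one variable, then $c=a^*a$ for a square matrix $a$, polynomial in $z$ of degree at most $N$, whose determinant has no zeros in the closed unit disc. The same holds with $aa^*$ in place of $a^*a$.
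\end{itemize}
\end{Theorem}

In (iii) we may take $a$ left invertible, by factorising $c-\varepsilon^2$ and appending the block $\varepsilon\one_m$.

The ring $K^*(\T^d)$ is the exterior algebra on the classes $\beta_j=[z_j]\in K^1(\T^d)$. We write $\beta_I$ for the ordered product over $I\subset\{1,\dots,d\}$. A continuous map $b\colon\T^d\to GL_m(\C)$ has a Toeplitz compression $T_b$ in direction $j$. This is a Fredholm operator on the Hilbert $C^*$-module $\ell^2(\N,C(\T^{d-1}))^m$, and the index theorem for families of Toeplitz operators~\cite{Atiyah} states that
\begin{equation}\label{eq:toeplitz}
 [b]=[\ev_j(b)]-\beta_j\Index(T_b)\in K^1(\T^d).
\end{equation}

\subsection{The Witt group and the signature}

By a \emph{form} we mean a finitely generated projective $R_d$-module with a non-singular Hermitian form. By Theorem~\ref{thm:known}(i), this amounts to an invertible self-adjoint matrix $h$ up to congruence.

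The range of a projection over $R_d$ is a positive form, and two projections are equivalent exactly when their ranges are isometric. Conversely, a positive form $h=a^*a$ is isometric to the range of the projection $ah^{-1}a^*$. We may therefore represent elements of $\calP_d$ by positive forms.

For any form $h$ of rank $n$,
\begin{equation}\label{eq:hyp}
 h\oplus(-h)=g^*\bigl(\one_n\oplus(-\one_n)\bigr)g,\qquad g=\frac12\begin{pmatrix}\one+h&\one-h\\ \one-h&\one+h\end{pmatrix}.
\end{equation}
Two forms have the same class in the Witt ring $W(R_d)$ if they become isometric after adding forms $\one_n\oplus(-\one_n)$. The positive and negative spectral bundles $E_\pm(h)$ over $\T^d$ define a ring homomorphism
\begin{equation}\label{eq:sig}
 \Sig\colon W(R_d)\to K^0(\T^d),\qquad \Sig(h)=[E_+(h)]-[E_-(h)]=\rank(h)-2[E_-(h)].
\end{equation}

\begin{Example}\label{ex:h0}
Write $z_j={\rm e}^{{\rm i}\theta_j}$ and let
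\[
 h_0=\begin{pmatrix}\sin\theta_1&f\\ f^*&\sin\theta_2\end{pmatrix},\qquad f=\tfrac12(1+z_1+z_2-z_1z_2).
\]
Since $|f|^2=1+\sin\theta_1\sin\theta_2$, we have $\det h_0=-1$, so $h_0$ is a form. Its normalised traceless part is a map $\T^2\to S^2$ that takes the value $\diag(1,-1)$ only at $(z_1,z_2)=({\rm i},-{\rm i})$. At this point $\partial_{\theta_1}f=-(1+{\rm i})/2$ and $\partial_{\theta_2}f=(1-{\rm i})/2$ are independent over $\R$. The degree is thus $\pm1$, and $\Sig(h_0)=\pm2\beta_1\beta_2$.
\end{Example}

For a commutative ring with involution $A$ containing $\frac12$, the symmetric $L$-groups form a $\Z/4$-graded, graded commutative ring $L^*(A)$ with $L^0(A)=W(A)$~\cite{Ranicki80}. For $\C$ with complex conjugation, the odd groups vanish, $L^0(\C)=\Z$ and $L^2(\C)=\Z\iota$. Here $\iota$ is the skew-Hermitian form $\langle{\rm i}\rangle$, and $\iota^2=\pm1$. We need the following case of the Novikov--Ranicki splitting theorem.

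\begin{Theorem}[\cite{Ranicki73}, see also \cite{MR,Ranicki80}]\label{thm:ranicki}
Let $A$ be as above and let $z^*=z^{-1}$. Suppose that finitely generated projective modules over $A$ and over $A[z^{\pm1}]$ are free. Let $\sigma\in L^1(A[z^{\pm1}])$ be the image of the symmetric signature of the circle. Then
\[
 L^n(A)\oplus L^{n-1}(A)\to L^n\bigl(A[z^{\pm1}]\bigr),\qquad (x,y)\mapsto x+\sigma y
\]
is an isomorphism for every $n$.
\end{Theorem}

The powers of two in the next statement go back to Lusztig's computation of signatures over tori~\cite{Lusztig}. See also~\cite{LN}.

\begin{Corollary}\label{cor:sig}
The map $\Sig$ is injective, with image $\bigoplus_{k\ge0}\bigoplus_{|I|=2k}2^k\Z\,\beta_I$.
\end{Corollary}
\begin{proof}
Let $\sigma_j$ be the class $\sigma$ for the variable $z_j$. By Theorem~\ref{thm:ranicki}, the elements $\iota^k\sigma_{i_1}\cdots\sigma_{i_{2k}}$ with $i_1<\dots<i_{2k}$ form a basis of $W(R_d)$. Up to sign, each is a product of $k$ copies of $w=\iota\sigma_1\sigma_2\in W(R_2)$ in disjoint pairs of variables.

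As $L^1(\C)=0$, the class $w$ vanishes at $z_1=z_2=1$. By \eqref{eq:sig}, $\Sig(w)$ is therefore an even multiple of $\beta_1\beta_2$. Since $W(R_2)=\Z\oplus\Z w$, Example~\ref{ex:h0} forces $\Sig(w)=\pm2\beta_1\beta_2$. The result follows because $\Sig$ is multiplicative.
\end{proof}

\section{Chiral unitaries and the Cayley transform over $R_d$}\label{sec:cayley}

\subsection{Products of two reflections}

Let $J=\one_p\oplus(-\one_q)$. A square matrix $g$ over $R_d$ is \emph{$J$-unitary} if $g^*Jg=J$. By \emph{stabilisation} we mean increasing $p$ and padding matrices with zero rows. The number $q$ is never increased in this process.

The next lemma converts a continuous solution of an inequality into an exact polynomial isometry.

\begin{Lemma}\label{lem:two}
Let $X_0$, $X_1$ be $(p+q)\times m$ matrices over $R_d$ such that $X_0^*JX_0=X_1^*JX_1=c$ and $X=(X_0\ X_1)$ is left invertible. Suppose that there are a real number $\varepsilon\ne0$ and a continuous matrix function $Y$ on $\T^d$ with
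\[
 X_0^*JY=X_1^*JY=c-\varepsilon,\qquad Y^*JY<c .
\]
Then, after stabilisation, there are $J$-unitary involutions $\Gamma_0$, $\Gamma_1$ over $R_d$ with $\Gamma_1\Gamma_0X_0=X_1$.
\end{Lemma}
\begin{proof}
Let $\ell X=\one$ and let $Y'$ be a Laurent polynomial uniformly close to $Y$. The matrix $X^*JY$ has entries in $R_d$, and hence so does
\[
 Y''=Y'+J\ell^*(X^*JY-X^*JY').
\]
We have $X^*JY''=X^*JY$, and $Y''$ is close to $Y$. Thus $c-Y''^*JY''>0$, and this matrix equals $a^*a$ by Theorem~\ref{thm:known}(iii).

Let $Z$ be obtained from $Y''$ by placing $a$ in new positive coordinates. Then $Z^*JZ=c$ and $X_i^*JZ=c-\varepsilon$. The differences $w_i=X_i-Z$ therefore satisfy $w_i^*Jw_i=2\varepsilon$ and $w_i^*JX_i=\varepsilon$. It follows that $\Gamma_i=\one-\varepsilon^{-1}w_iw_i^*J$ is a $J$-unitary involution that exchanges $X_i$ and $Z$.
\end{proof}

\begin{Corollary}\label{cor:witt}
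Let $v$, $v'$ be left invertible matrices over $R_d$ with $v^*v=v'^*v'$. After stabilisation, $v'=uv$ for a unitary $u$ over $R_d$.
\end{Corollary}
\begin{proof}
Put $c=v^*v>0$ and $X_\phi=\left(\begin{smallmatrix}\cos\phi\;v\\ \sin\phi\;v'\end{smallmatrix}\right)$. For $0\le\phi<\psi\le\pi/2$, the matrix $(X_\phi\ X_\psi)$ is left invertible and $X_\phi^*X_\psi=\kappa c$, where $\kappa=\cos(\psi-\phi)$. Fix $0<\varepsilon<c$ and let
\[
 Y=(1+\kappa)^{-1}(X_\phi+X_\psi)\bigl(\one-\varepsilon c^{-1}\bigr).
\]
Then $X_\phi^*Y=X_\psi^*Y=c-\varepsilon$ and $Y^*Y=\frac{2}{1+\kappa}\,c\,(\one-\varepsilon c^{-1})^2$. As $\|\one-\varepsilon c^{-1}\|<1$, we have $Y^*Y<c$ once $\psi-\phi$ is small. Finitely many applications of Lemma~\ref{lem:two} with $q=0$ carry $X_0$ to $X_{\pi/2}$.
\end{proof}

\subsection{The Cayley transform}

The Cayley transform of a banded self-adjoint operator is rarely banded. We use a variant modelled on Wall's parametrisation of unitary groups~\cite{Wall}.

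\begin{Definition}
A matrix $\omega\in GL_m(R_d)$ is \emph{accretive} if $\re\omega=\frac12(\omega+\omega^*)>0$. For such $\omega$ and a left invertible $v$ with $v^*v=\omega+\omega^*$, we put
\[
 \calC(\omega,v)=\one-v\omega^{-1}v^* .
\]
\end{Definition}

For $v=\one$ and $\omega=\frac12(\one+{\rm i}H)$, this formula gives $(H+{\rm i})(H-{\rm i})^{-1}$. In general, for any invertible $\omega$ and left invertible $v$, expanding the product shows that
\begin{equation}\label{eq:unitary}
 \one-v\omega^{-1}v^*\ \text{is unitary}\quad\Longleftrightarrow\quad v^*v=\omega+\omega^* .
\end{equation}
A suitable $v$ exists for every accretive $\omega$ by Theorem~\ref{thm:known}(iii). By Corollary~\ref{cor:witt}, different choices give unitaries that are conjugate in $U(R_d)$. We thus have a well-defined class $[\calC(\omega)]\in\calW_d$. It vanishes for constant $\omega$, and $[\calC(g^*\omega g)]=[\calC(\omega)]$ for invertible $g$ because $\calC(g^*\omega g,vg)=\calC(\omega,v)$.

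This class behaves like a determinant.

\begin{Lemma}\label{lem:schur}
Let $\omega=(\omega_{ij})_{i,j=1}^2$ be an accretive block matrix with $\omega_{11}$ invertible. Then $\omega_{11}$ and its Schur complement are accretive, and
\[
 [\calC(\omega)]=[\calC(\omega_{11})]+\bigl[\calC\bigl(\omega_{22}-\omega_{21}\omega_{11}^{-1}\omega_{12}\bigr)\bigr].
\]
The same holds with the two indices exchanged.
\end{Lemma}
\begin{proof}
Let $g^*=\left(\begin{smallmatrix}\one&0\\-\omega_{21}\omega_{11}^{-1}&\one\end{smallmatrix}\right)$. Then $g^*\omega g$ is accretive and upper triangular, with the two stated matrices on its diagonal. So we may assume that $\omega_{21}=0$. Write $v=(v_1\ v_2)$. Each $v_i$ is left invertible with $v_i^*v_i=\omega_{ii}+\omega_{ii}^*$, and $v_1^*v_2=\omega_{12}$. Multiplying out gives $\calC(\omega,v)=\calC(\omega_{11},v_1)\,\calC(\omega_{22},v_2)$. The last claim follows by a congruence that permutes the blocks.
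\end{proof}

\begin{Proposition}\label{prop:homotopy}
Let $\omega_t\in SL_m(R_d[t])$ be accretive for every $t\in[0,1]$. Then $[\calC(\omega_t)]\in\calW_d$ does not depend on $t\in[0,1]$.
\end{Proposition}
\begin{proof}
First let $\omega$ be accretive with $\re\omega\ge\delta>0$. Let $x$ be a column and $y$ a row over $R_d$ with $\|x\|\,\|y\|<\delta$ and $y\omega^{-1}x=0$. After rescaling, $\|x\|,\|y\|<\sqrt\delta$. The matrix $\left(\begin{smallmatrix}\omega&x\\ y&1\end{smallmatrix}\right)$ is then accretive, and its two Schur complements are $1$ and $\omega-xy$. Lemma~\ref{lem:schur} gives
\begin{equation}\label{eq:small}
 [\calC(\omega-xy)]=[\calC(\omega)].
\end{equation}

Adding an identity block does not change the class. By Theorem~\ref{thm:known}(ii), we may therefore assume that $\omega_t$ is a product of finitely many elementary matrices $e_{ij}(f(t))$. Fix $t$ and pass from $\omega_t$ to $\omega_{t'}$ by changing one factor at a time. Each step replaces a product $\omega=g_1g_2$ by
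\[
 g_1e_{ij}(\eta)g_2=\omega-xy,\qquad \eta=f(t')-f(t),
\]
where $x$ is $-\eta$ times the $i$th column of $g_1$ and $y$ is the $j$th row of $g_2$. Here $y\omega^{-1}x=0$ because $i\ne j$. As $t'\to t$, we have $\eta\to0$, the $g_i$ stay bounded and all intermediate matrices tend to $\omega_t$. Hence \eqref{eq:small} applies at each step, and the class is locally constant in $t$.
\end{proof}

\subsection{Connection to the index of a pair of projections}

\begin{Theorem}\label{thm:split}
For each $j$, the map $(\ev_j,\Ind_j)\colon\calW_d\to\calW_{d-1}\oplus\calP_{d-1}$ is an isomorphism.
\end{Theorem}
\begin{proof}
Write $z=z_j$ and $R_d=B[z^{\pm1}]$. By \eqref{eq:section}, the homomorphism $([V],[P])\mapsto[V]+[z^P]$ is a right inverse. We must show that every $[U]$ is in its image. After multiplying by a power of $z$, we may assume that $U\in U_n(R_d)$ is a polynomial in $z$ of degree at most $N$, with $N\ge1$.

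We begin with the usual state space realisation of $U$. Give $H=B[z]^n$ the coefficientwise $B$-valued inner product. Since $z^NH\subset UH\subset H$, the projection $P=\chi_0-U\chi_0U^*$ is supported on the polynomials of degree less than $N$. We regard it as an element of $M_{Nn}(B)$. Its range $M$ satisfies $H=M\oplus UH$. The orthogonal complement of $zUH$ in $H$ then has two orthogonal decompositions,
\[
 M\oplus UB^n=zM\oplus B^n .
\]
So the equation $f+U\xi=zf'+\xi'$ defines a unitary $\Sigma\colon(f,\xi)\mapsto(f',\xi')$ on $M\oplus B^n$. Extend it by $-\one$ on $\Ran(\one-P)$ to obtain $\Sigma\in U_{Nn+n}(B)$. The upper left block of $\Sigma$ is $A-(\one-P)$, where $A=PAP$ is the backward shift $f\mapsto(f-f(0))/z$ on $M$. In particular, $A$ is a nilpotent contraction.

Let $F=(\one_n\ \ z\one_n\ \cdots\ z^{N-1}\one_n)P$. The definition of $\Sigma$ says that $(F\ \ U)=(zF\ \ \one)\Sigma$. Therefore the unitary
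\[
 \Theta=\bigl(z^P\oplus\one\bigr)\,\Sigma\,(\one\oplus U^*)
\]
satisfies $(F\ \ \one)\Theta=(F\ \ \one)$, and hence also $\Theta(F\ \ \one)^*=(F\ \ \one)^*$. These two identities express $\one-\Theta$ through its upper left block. That block is $g(\one-zA)g$ with $g=P+\sqrt2(\one-P)$, and we obtain
\[
 \Theta=\one-v(\one-zA)v^*,\qquad v=\begin{pmatrix}\one\\-F\end{pmatrix}g .
\]

Put $\omega_t=(\one-tzA)^{-1}$, which lies in $SL_{Nn}(R_d[t])$ because $A$ is nilpotent. Since $v$ is left invertible, \eqref{eq:unitary} shows that $\omega_1$ is accretive and $\Theta=\calC(\omega_1,v)$. For $0\le t<1$ we have $\re(\one-tzA)\ge1-t$, so $\omega_t$ is accretive too. Proposition~\ref{prop:homotopy} gives $[\Theta]=[\calC(\one)]=0$. Thus $[U]=[\Sigma]+[z^P]$.
\end{proof}

\section{An index formula and the classification}\label{sec:class}

\subsection{From winding numbers to projections}

\begin{Definition}
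A \emph{frame} is a $(p+q)\times q$ matrix $X=\left(\begin{smallmatrix}a\\ b\end{smallmatrix}\right)$ over $R_d$, with $b$ of size $q\times q$, such that $X^*JX=-\one$. Its \emph{complement} $M_X$ is the range of the idempotent $\one+XX^*J$, with the form induced by $J$.
\end{Definition}

The frame condition reads $b^*b=\one+a^*a$. So $b$ is pointwise invertible and has a class in $K^1(\T^d)$. The complement is non-singular, and it is positive because the columns of $X$ span a maximal negative subspace at each point. Its class $[M_X]\in\calP_d$ is unchanged by stabilisation and by $J$-unitaries. By Theorem~\ref{thm:known}(iii), every $b\in M_q(R_d)$ with $b^*b>\one$ belongs to a frame in which $a$ is left invertible.

\begin{Lemma}\label{lem:frames}
Let $X_i=\left(\begin{smallmatrix}a_i\\ b_i\end{smallmatrix}\right)$, $i\in\{0,1\}$, be frames with the same $q$. If $\re(b_0^*b_1)>\one$ and one of the $a_i$ is left invertible, then $[M_{X_0}]=[M_{X_1}]$.
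\end{Lemma}
\begin{proof}
Stabilise so that $a_0$ and $a_1$ occupy disjoint sets of rows, and say that $a_0$ is left invertible. A left inverse of $a_0$, padded with zeros, sends $(X_0\ X_1)$ to $(\one\ \ 0)$, while $-X_1^*J$ sends it to $(b_1^*b_0\ \ \one)$. Hence $(X_0\ X_1)$ is left invertible.

The difference $w=X_0-X_1$ satisfies $w^*Jw=2\re(b_0^*b_1)-2>0$. Consider the continuous matrix
\[
 Y_0=X_0-w(w^*Jw)^{-1}w^*JX_0 .
\]
Since $w^*JY_0=0$, we have
\[
 X_0^*JY_0=X_1^*JY_0=Y_0^*JY_0=-k,\qquad k=\one+X_0^*Jw(w^*Jw)^{-1}w^*JX_0\ge\one .
\]
For large $\lambda$, the matrix $Y=\lambda Y_0k^{-1}$ satisfies $X_i^*JY=-\lambda$ and $Y^*JY=-\lambda^2k^{-1}<-\one$. Now apply Lemma~\ref{lem:two} with $c=-\one$ and $\varepsilon=\lambda-1$.
\end{proof}

For a $J$-unitary $g$, let $g_-$ denote its lower right $q\times q$ block. The last $q$ columns of $g$ form a frame, so $g_-$ is pointwise invertible.

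\begin{Proposition}\label{prop:exact}
There is a surjective homomorphism $\partial\colon K^1(\T^d)\to\calP_d$ with $\partial[b]=[M_X]$ for every frame $X=\left(\begin{smallmatrix}a\\ b\end{smallmatrix}\right)$. Its kernel is the set of classes $[g_-]$, where $g$ runs over the $J$-unitaries over $R_d$ for all $p$ and $q$.
\end{Proposition}
\begin{proof}
By polynomial approximation and scaling, every class in $K^1(\T^d)$ comes from a frame. Direct sums of frames add both $[b]$ and $[M_X]$. In particular, replacing $b$ by $b\oplus\one$ and $a$ by $(a\ \ 0)$ does not change $M_X$.

To see that $\partial$ is well defined, it is therefore enough to compare two frames whose lower blocks $b$, $b'$ are homotopic as maps $\T^d\to GL_q(\C)$. Subdividing the homotopy and approximating, we find pointwise invertible $b_0=b,b_1,\dots,b_r=b'$ over $R_d$ with $\re(b_l^*b_{l+1})>0$. For large $\lambda$, complete each $\lambda b_l$ to a frame with left invertible upper block. Lemma~\ref{lem:frames} then applies to consecutive terms of the sequence $b,\lambda b_0,\dots,\lambda b_r,b'$.

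Let $h$ be a positive form of rank $n$. Then $\Sig(h)=\Sig(\one_n)$, so by Corollary~\ref{cor:sig} there is an isometry
\[
 h\oplus\one_q\oplus(-\one_q)\cong\one_{n+q}\oplus(-\one_q)
\]
for some $q$. The image of the standard basis of the summand $-\one_q$ is a frame with complement $h\oplus\one_q$. Thus $\partial$ is surjective.

Finally, $[M_X]=0$ means that $M_X$ has an orthonormal basis after stabilisation. This says exactly that $X$ becomes the last $q$ columns of a $J$-unitary.
\end{proof}

\subsection{The index formula}

We compute $[g_-]$ by cutting $g$ along a hyperplane. Write $z=z_j$ and $R_d=B[z^{\pm1}]$, and let $g$ be a $J$-unitary that is polynomial in $z$. Give $B[z^{\pm1}]^{p+q}$ the $B$-valued form $\sum_kf_k^*Jf'_k$, which $g$ preserves, and let $H=B[z]^{p+q}$.

The idempotents $\chi_0$ and $g\chi_0g^{-1}$ are self-adjoint for this form, and $z^NH\subset gH\subset H$ for some $N$. Their difference is thus a self-adjoint idempotent supported in finitely many degrees. Its range is a form $h_g$ over $B$, and $H=gH\oplus h_g$ is an orthogonal decomposition.

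\begin{Proposition}\label{prop:formula}
We have $[g_-]=[\ev_j(g_-)]+\beta_j[E_-(h_g)]$ in $K^1(\T^d)$.
\end{Proposition}
\begin{proof}
At each point of $\T^{d-1}$, the space $\ell^2(\N)^{p}\oplus\ell^2(\N)^q$ is the $J$-orthogonal direct sum of the closed subspaces
\[
 N_+=g\,\ell^2(\N)^p\oplus E_+(h_g),\qquad N_-=g\,\ell^2(\N)^q\oplus E_-(h_g).
\]
The form $J$ is positive on $N_+$ and negative on $N_-$. Let $\pi_-$ be the coordinate projection onto $\ell^2(\N)^q$. It is bounded below on $N_-$, because $2\|\pi_-f\|^2\ge\|f\|^2$ there. A vector of $\ell^2(\N)^q$ orthogonal to $\pi_-N_-$ is $J$-orthogonal to $N_-$, so it lies in $N_+$ and must vanish. Hence
\[
 (T_{g_-},\pi_-)\colon\ \ell^2(\N)^q\oplus E_-(h_g)\to\ell^2(\N)^q
\]
is invertible at every point. This gives $\Index(T_{g_-})=-[E_-(h_g)]$, and we conclude by \eqref{eq:toeplitz}.
\end{proof}

\begin{Theorem}\label{thm:main}
The kernel of $\partial$ is generated by $\beta_1,\dots,\beta_d$ and the classes $2^{k-1}\beta_I$ with $|I|=2k+1\ge3$. Consequently
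\[
 \calP_d\cong\bigoplus_{k\ge2}\bigl(\Z/2^{k-1}\bigr)^{\binom{d}{2k+1}},\qquad
 \calW_d\cong\bigoplus_{k\ge2}\bigl(\Z/2^{k-1}\bigr)^{\binom{d}{2k+2}}.
\]
In particular, $\calP_d=0$ if and only if $d\le4$, and $\calW_d=0$ if and only if $d\le5$.
\end{Theorem}
\begin{proof}
Let $|I|=2k+1\ge3$ and fix $j\in I$. Let $g$ be $J$-unitary. Multiplying $g$ by a power of $z_j$ only changes the coefficient of $\beta_j$ in $[g_-]$, so we may assume that $g$ is polynomial in $z_j$. By Proposition~\ref{prop:formula} and \eqref{eq:sig}, the coefficient of $\beta_I$ in $[g_-]$ is $\pm\frac12$ times the coefficient of $\beta_{I\setminus\{j\}}$ in $\Sig(h_g)$. By Corollary~\ref{cor:sig}, it lies in $2^{k-1}\Z$.

Conversely, $\beta_j\in\ker\partial$, as we see from $p=0$, $q=1$ and $g=z_j$. Choose a form $h$ in the other variables with $\Sig(h)=2^k\beta_{I\setminus\{j\}}$. The automorphism $z_j\one\oplus\one$ of $h\oplus(-h)$ corresponds under \eqref{eq:hyp} to a $J$-unitary $g$ with $\ev_j(g)=\one$ and $h_g\cong h$. Thus $[g_-]=\beta_j[E_-(h)]$, which is $\pm2^{k-1}\beta_I$ modulo $\Z\beta_j$.

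Together with Proposition~\ref{prop:exact}, this determines $\ker\partial$ and $\calP_d$. Since $\calW_0=0$, Theorem~\ref{thm:split} gives $\calW_d\cong\bigoplus_{l<d}\calP_l$. Finally, $\sum_{l<d}\binom{l}{2k+1}=\binom{d}{2k+2}$.
\end{proof}

\begin{Example}\label{ex:wilson}
Let $\gamma_1,\dots,\gamma_5\in M_4(\C)$ be anti-commuting self-adjoint unitaries, and consider the Wilson--Dirac symbol
\[
 b=\sum_{j=1}^5\cos\theta_j-4+{\rm i}\sum_{j=1}^5\sin\theta_j\,\gamma_j,\qquad
 b^*b=1+\frac12\sum_{i<j}|1-z_i|^2|1-z_j|^2 .
\]
Stacking the ten blocks $2^{-1/2}(1-z_i)(1-z_j)\one_4$ above $b$ gives a frame $X$ with $p=40$ and $q=4$. The normalised coefficient vector of $b$ is a map $\T^5\to S^5$ of degree $\pm1$, so $[b]=\pm\beta_1\cdots\beta_5$. Any projection $P$ with range isometric to $M_X$ therefore generates $\calP_5\cong\Z/2$, and the walk $z_6^P$ generates $\calW_6\cong\Z/2$.

Write $P=ah^{-1}a^*$ with $h=a^*a$. The columns of $a$ generate a compactly supported basis of $\Ran(P)$, and those of $ah^{-1/2}$ generate an exponentially decaying orthonormal basis. The obstruction only appears when both properties are required.
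\end{Example}

Chiral unitaries are never obstructed.

\begin{Corollary}
If $\Gamma_0,\Gamma_1\in M_n(R_d)$ are self-adjoint unitaries, then $[\Gamma_0\Gamma_1]=0$ in $\calW_d$, for every $d$.
\end{Corollary}
\begin{proof}
For a projection $P$, the map $\lambda\mapsto[\lambda P+\one-P]$ is a homomorphism from the divisible group $\T$ to the finite group $\calW_d$. It is therefore zero. Take $\lambda=-1$.
\end{proof}

\section{Wannier bases and position-dependent coins}\label{sec:strong}

\subsection{The strong index}

\begin{Definition}
For $d=2k+1\ge5$, the \emph{strong index} $\nu\colon\calP_d\to\Z/2^{k-1}$ sends $\partial x$ to the coefficient of $\beta_1\cdots\beta_d$ in $x$. For other $d$ we put $\nu=0$. For $U\in U_n(R_d)$ we put $\nu(U)=\nu(\Ind_d(U))$.
\end{Definition}

By Theorem~\ref{thm:main} and \eqref{eq:section}, the strong index is well defined and takes all values, both for projections and for walks.

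Viewing cubes of side $L$ as single cells gives a \emph{regrouping} map $r_L\colon M_n(R_d)\to M_{nL^d}(R_d)$. It is a $*$-homomorphism that preserves constant coins and sends shifts to monomial matrices. Hence it acts on $\calP_d$ and $\calW_d$.

\begin{Lemma}\label{lem:weak}
Let $L=2^d$. If $x\in\calP_d$ or $x\in\calW_d$ has $\nu(x)=0$, then $r_L(x)=0$.
\end{Lemma}
\begin{proof}
By construction, $\partial$ commutes with the inclusions $R_{d-1}\subset R_d$ and with each $\ev_j$. Theorems~\ref{thm:split} and~\ref{thm:main} then show that $x$ is a sum of classes of matrices that each omit some variable. Such a matrix regroups into a direct sum of $L$ equal matrices, one for each value of the omitted coordinate in a cube. Both groups are annihilated by $L$.
\end{proof}

In the other direction, we adapt a device from Pedersen's description of negative $K$-theory~\cite{Pedersen}. It trades a direction without symmetry for a translation-invariant one.

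\begin{Proposition}\label{prop:robust}
If $x\in\calP_d$ maps to zero in $\calP_d^\varnothing$, then $\nu(x)=0$.
\end{Proposition}
\begin{proof}
Let $P$ be a $D$-invariant banded projection on $\calH$. Add a lattice direction labelled $0$, and form the unitary $z_0^P$ on $\ell^2(\Z)\otimes\calH$. Put $\Phi_j[P]=\Ind_j(z_0^P)$ and rename direction $0$ as $j$. By \eqref{eq:swap} and Lemma~\ref{lem:add}, this class is additive in $P$ and respects $\sim$. It vanishes for $P=\one_\calH$. We obtain homomorphisms
\[
 \Phi_j\colon\calP_d^D\to\calP_d^{D\cup\{j\}}
\]
that commute with the forgetful maps. In particular, the endomorphism $\Phi_d\cdots\Phi_1$ of $\calP_d$ factors through $\calP_d^\varnothing$.

Call $y\in\calP_d$ \emph{primitive} if $\ev_i(y)=0$ for all $i$. If $y=[P]$ is primitive, so is $\Phi_j(y)$. Indeed, $\Phi_j$ commutes with $\ev_i$ for $i\ne j$, and $\ev_0(z_0^P)=\one$. Suppose in addition that $\Phi_j(y)=0$. Then $[z_0^P]\in\calW_{d+1}$ is annihilated by both $\ev_j$ and $\Ind_j$, so it is zero by Theorem~\ref{thm:split}. Hence $y=\Ind_0(z_0^P)=0$. It follows that $\Phi_d\cdots\Phi_1$ is injective on primitive classes, and thus so is $\calP_d\to\calP_d^\varnothing$.

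Now let $d\ge5$ be odd. Write $x=y+y'$, where $y$ is a multiple of $\partial(\beta_1\cdots\beta_d)$ and $\nu(y')=0$. By Lemma~\ref{lem:weak}, $y'$ vanishes in $\calP_d^\varnothing$, and therefore so does $y$. But $y$ is primitive, so $y=0$.
\end{proof}

\subsection{Compactly supported Wannier bases}

\begin{Theorem}\label{thm:wannier}
Let $P\in M_n(R_d)$ be a projection. The following are equivalent.
\begin{itemize}\itemsep=0pt
\item[$(i)$] $\nu(P)=0$.
\item[$(ii)$] For some $L$, the $L\Z^d$-translates of finitely many finitely supported vectors form an orthonormal basis of $\Ran(P)\subset\ell^2(\Z^d,\C^n)$.
\item[$(iii)$] $\Ran(P)$ has an orthonormal basis whose supports have bounded diameter.
\end{itemize}
These conditions hold for all $P$ if and only if $d\le3$ or $d$ is even.
\end{Theorem}

The proof uses a cancellation lemma.

\begin{Lemma}\label{lem:cancel}
Let $Q$ be a projection over $R_d$ of rank $m>2s$ with $Q\oplus\one_s\sim\one_{m+s}$. Then $r_L(Q)\sim\one_{mL^d}$ for large $L$.
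\end{Lemma}
\begin{proof}
There is an $(m+s)\times s$ isometry $v_0$ over $R_d$ with $\one-v_0v_0^*\sim Q$. Let $r$ be its bandwidth, and let $v_1$ be a constant isometry of the same size. Consider the vectors supported in a cube of side $L$ that are orthogonal to the ranges of $v_0$ and $v_1$. They form a space of dimension at least $mL^d-s(L+2r)^d$, which exceeds $sL^d$ for large $L$.

After regrouping, there is thus a constant isometry $w$ of the same size as the $v_i$ with $w^*v_i=0$. The self-adjoint unitary $\Gamma_i=\one-(v_i-w)(v_i-w)^*$ exchanges $v_i$ and $w$. So $\Gamma_1\Gamma_0$ conjugates $\one-v_0v_0^*$ to the constant projection $\one-v_1v_1^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wannier}]
Clearly (ii) implies (iii), and (iii) implies (i) by Proposition~\ref{prop:robust}. Assume (i) and $P\ne0$. By Lemma~\ref{lem:weak}, after regrouping we have $P\oplus\one_t\sim\one_{m+t}$ with $m=\rank P\ge3$. We remove the $t$ trivial summands one at a time by Lemma~\ref{lem:cancel}. Each further regrouping multiplies all ranks by the same factor, so the rank hypothesis holds at each of the $t$ steps. This gives (ii).
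\end{proof}

\subsection{Factorisation into shifts and coins}

Consider a partition of the standard basis of a cell space into sets of bounded diameter. A \emph{layer} is a direct sum of unitaries, called gates, on the spans of the sets of such a partition. It is periodic if the partition and the gates are.

\begin{Theorem}\label{thm:walks}
Let $U\in U_n(R_d)$. The following are equivalent.
\begin{itemize}\itemsep=0pt
\item[$(i)$] $\nu(U)=0$.
\item[$(ii)$] $U$ is a finite product of conditional shifts $S_j^{\pm1}$ and periodic coins on $\ell^2(\Z^d,\C^n)$.
\item[$(iii)$] For some cell space $\calH$, the unitary $U\oplus\one_\calH$ is a finite product of layers and banded permutations of the standard basis, none of which need be periodic.
\end{itemize}
These conditions hold for all $U$ if and only if $d\le4$ or $d$ is odd.
\end{Theorem}
\begin{proof}
Clearly (ii) implies (iii). If $G$ is a layer or a banded permutation, then the range of $G\chi_0G^*s_l$ has an orthonormal basis whose supports have bounded diameter. So (iii) implies that $\Ind_d(U)$ vanishes in $\calP_{d-1}^\varnothing$, and (i) follows from Proposition~\ref{prop:robust}.

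Assume (i). The determinant of $U$ is a constant times a monomial, so after multiplying by shifts we may take it to be constant. This settles the case $n=1$. Let $n\ge2$.

\emph{Step 1: periodic layers are products as in $(ii)$.} Each gate is a product of unitaries that act on two basis vectors $(x,a)$ and $(y,b)$, where $x,y$ are sites and $a,b$ are components. It suffices to treat one periodic family of these. If $a\ne b$, conjugating by the translation of component $a$ by $y-x$ turns the family into a periodic coin. If $a=b$, then $x$ and $y$ are distinct modulo the period lattice, because the translates of a gate are disjoint. Conjugating by a periodic coin that permutes the components at the translates of $x$ reduces this to the first case.

It remains to write $U$ as a product of periodic layers, and for this we may regroup. The determinant stays constant, since $\det r_L(U)(z^L)=\prod_\zeta\det U(\zeta z)$, where $\zeta$ runs over the $d$-tuples of $L$th roots of unity. By Lemma~\ref{lem:weak}, we may assume that $U\oplus\one_s\in E_{n+s}(R_d)$.

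\emph{Step 2: $U\oplus\one_s$ is a product of translation-invariant layers.} If $C$ is a constant coin and $\Delta$ is diagonal with monomial entries, then $\Delta C\Delta^{-1}$ is a layer. Moving all shifts to one side writes $U\oplus\one_s$ as a product of such layers and one diagonal matrix of determinant $1$. The latter is a product of blocks $\diag(z^\alpha,z^{-\alpha})=(\Delta\tau\Delta^{-1})\tau$, where $\Delta=\diag(z^\alpha,1)$ and $\tau$ is the flip. So $U\oplus\one_s=G_1\cdots G_r$ for layers $G_l$, whose gates have diameter at most some $\rho_0\ge1$.

\emph{Step 3: removing the auxiliary components.} As in~\cite{FHH}, the idea is to borrow idle degrees of freedom. Tile the lattice by cubes of side $L$, and define the depth of a site as its distance to the complement of its cube. Write $G_l=G_l'G_l''$, where $G_l'$ consists of the gates whose sites all have depth greater than $l\rho_0$. Then $G_l''$ acts at depth at most $(l+1)\rho_0$, so it commutes with $G_{l'}'$ for $l'>l$. Thus
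\[
 U\oplus\one_s=(G_1'\cdots G_r')\,G_1''\cdots G_r'' .
\]
Fix $\rho\ge(r+1)\rho_0$ larger than the bandwidth of $U$, and call a basis vector \emph{deep} if its depth exceeds $\rho$. Since $U$ maps the deep vectors of a cube into that cube, there is a periodic layer $C$, with one gate per cube, such that $CU$ fixes all deep vectors. We have
\[
 CU\oplus\one_s=G_0''G_1''\cdots G_r'',\qquad G_0''=(C\oplus\one_s)G_1'\cdots G_r' .
\]
Here $G_0''$ is a periodic layer with one gate per cube. The left-hand side and $G_1'',\dots,G_r''$ fix all deep vectors, and hence so does $G_0''$.

A cube contains $O(L^{d-1})$ auxiliary basis vectors that are not deep, and at least $(L-2\rho)^d$ deep vectors of the original space. For large $L$, let $\pi$ be a periodic involution of the basis that exchanges the former with some of the latter within each cube, and fixes all other vectors. Then $\pi$ commutes with $CU\oplus\one_s$, and each $\pi G_l''\pi$ is a periodic layer that fixes every auxiliary vector. Restricting to the original space writes $CU$, and hence $U$, as a product of periodic layers.
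\end{proof}

\subsection{The planar case}

For $d=2$, no regrouping is needed in Theorem~\ref{thm:wannier}. The proof is independent of the preceding sections, and follows the pattern of strong approximation arguments for arithmetic groups.

\begin{Theorem}\label{thm:plane}
Every $h\in GL_n(R_2)$ with $h>0$ equals $a^*a$ for some $a\in GL_n(R_2)$. Consequently, every projection over $R_2$ is equivalent to some $\one_m$, and every isometry over $R_2$ can be completed to a unitary over $R_2$ by adding columns.
\end{Theorem}

Write $R_2=\C[x^{\pm1},y^{\pm1}]$. Let $\calO\subset\C(y)$ be the ring of functions without poles on the unit circle, and let $\mathbb D^\times=\{0<|y|<1\}$. We use the following consequence of Theorem~\ref{thm:known}(iv):
\begin{equation}\label{eq:FR}
 c\in SL_n(\calO),\ c>0\quad\Longrightarrow\quad c=k^*k\ \text{ with }k\in SL_n(\calO)\text{ regular for }|y|\le1 .
\end{equation}
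To obtain it, choose a polynomial $q$ without zeros in the closed disc such that $q^*qc$ is a Laurent polynomial, factorise $q^*qc$ and divide by $q$. The determinant of the factor is constant by the maximum principle, and can be normalised to $1$.

\begin{Lemma}\label{lem:approx}
Let $f\in\C(y)$, let $Z\subset\mathbb D^\times$ be a finite set that contains the poles of $f$ in $\mathbb D^\times$, and let $N\ge1$. There is a unitary $u\in SL_2(\calO)$, regular on $\mathbb D^\times\setminus Z$, such that $u-e_{12}(f)$ vanishes to order $N$ on $Z$.
\end{Lemma}
\begin{proof}
By interpolation we may assume that $f\in\calO$. Applying \eqref{eq:FR} to $e_{12}(f)^*e_{12}(f)$ gives $e_{12}(f)=u_0k$, where $u_0$ is unitary and regular on $\mathbb D^\times\setminus Z$. It now suffices to approximate $k$ to high order on $Z$ by some $u_1\in SU_2(\C[y^{\pm1}])$, and to take $u=u_0u_1$.

Let $s$ be a polynomial whose zeros lie in $Z$, and put $A=\C[y]/(s)$. We claim that $SU_2(\C[y^{\pm1}])$ maps onto the connected real Lie group $SL_2(A)$. The conjugates of $SU(2)$ by the matrices $\diag(y^l,1)$, $l\in\Z$, generate a connected Lie subgroup of $SL_2(A)$. Its Lie algebra contains $\left(\begin{smallmatrix}0&\varphi\\-\varphi^*&0\end{smallmatrix}\right)$ for every $\varphi\in\C[y^{\pm1}]$. As $s$ and $s^*$ are coprime, the residues of $\varphi$ and $\varphi^*$ modulo $s$ can be prescribed independently. So this Lie algebra contains all off-diagonal matrices, and these generate $\mathfrak{sl}_2(A)$.
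\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
The determinant of $h$ is a positive unit, hence constant, and we scale it to $1$. Let $N\geq1$ bound the degree of $h^{-1}$ in $x$. There is a unique $F=\one+F_1x+\dots+F_Nx^N$ with $F_l\in M_n(\calO)$ such that the coefficients of $x,\dots,x^N$ in $hF$ vanish. Indeed, this is a block Toeplitz system that is positive definite for $|y|=1$.

Fix $y$ on the circle and write $h^{-1}=pp^*$ as in Theorem~\ref{thm:known}(iv). Then $\det p$ is constant, so $hp=(p^*)^{-1}$ is a polynomial in $x^{-1}$. By uniqueness, $F=p\,p(0)^{-1}$. Hence $\det F=1$ and $F^*hF$ is independent of $x$, first for $|y|=1$ and then identically. By \eqref{eq:FR}, we obtain $h=b^*b$ with $b\in SL_n(\calO[x^{\pm1}])$.

It remains to remove the poles of $b$. The ring $\C(y)[x^{\pm1}]$ is Euclidean, so $b^{-1}$ is a product of matrices $e_{ij}(fx^l)$ with $f\in\C(y)$. Each of them is conjugate to $e_{ij}(f)$ by a diagonal matrix of powers of $x$. Let $Z$ contain the poles in $\mathbb D^\times$ of all these $f$. Approximate each factor by Lemma~\ref{lem:approx}, and let $w\in SL_n(\calO[x^{\pm1}])$ be the product of the resulting unitaries.

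If the order of approximation is high enough, $a=wb$ is regular on $Z$. Both $w$ and $b$ are regular at all other points with $0<|y|\le1$. Moreover, $\det a=1$ and $a^*a=h$. Thus $a^*=ha^{-1}$ is also regular for $0<|y|\le1$, which means that $a$ is regular for $1\le|y|<\infty$. Therefore $a\in SL_n(R_2)$.

This shows that every positive form over $R_2$ has an orthonormal basis, which is the statement about projections. For an isometry $v$, apply it to $\one-vv^*$.
\end{proof}

\begin{Remarks}\quad
\begin{itemize}\itemsep=0pt
\item[(1)] Whether a unit vector of multivariate trigonometric polynomials can be completed to a unitary of the same kind is the matrix extension problem of wavelet and filter bank theory~\cite{KPS,Park}. Theorem~\ref{thm:plane} answers it in two variables. Applied to the polyphase vector of a refinement mask, it shows that every multiresolution analysis of $L^2(\R^2)$ with a compactly supported orthonormal scaling function has compactly supported, complex-valued, orthonormal wavelets. We do not settle the extension problem for $d\ge3$.
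\item[(2)] The obstructions in Theorems~\ref{thm:wannier} and~\ref{thm:walks} rule out arbitrary bases and protocols, but our existence results assume that $P$ or $U$ is translation invariant. The classification of banded unitaries with no periodicity at all is not addressed here.
\end{itemize}
\end{Remarks}

\end{document}
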